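# The exponent 57/184 in the circle and divisor problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error terms in the Gauss circle problem and the Dirichlet divisor problem are $O_\varepsilon(X^{57/184+\varepsilon})$, where $57/184=0.30978\ldots$. The best previous exponent was $293/940=0.31170\ldots$. The main step is a weighted twelfth moment estimate for the first spacing problem of the Bombieri–Iwaniec method.

## 1. Introduction

Let
$$E(X)=\#\{(m,n)\in\mathbb Z^2:m^2+n^2\le X\}-\pi X,\qquad \Delta(X)=\sum_{n\le X}d(n)-X\log X-(2\gamma-1)X .$$
Both are conjectured to be $O(X^{\theta+\varepsilon})$ with $\theta=1/4$. The classical exponent is $1/3$. The principal recent results are the following.

| Authors | $\theta$ |
|---|---|
| Iwaniec–Mozzochi [IM], 1988 | $7/22=0.31818\ldots$ |
| Huxley [Hu], 2003 | $131/416=0.31490\ldots$ |
| Li–Yang [LY], 2023 | $0.31448\ldots$ |
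| Cen–Gao–Zhang–Zhang [CGZZ], 2026 (circle) | $209/670=0.31194\ldots$ |
| Wang [Wa], 2026 | $293/940=0.31170\ldots$ |

We improve these exponents. The conjecture itself remains open.

**Theorem 1.** *For every $\varepsilon>0$ and $X\ge2$,*
$$|E(X)|+|\Delta(X)|\ll_\varepsilon X^{57/184+\varepsilon}.$$

The proof concerns the sums
$$W=\sum_{a,b}w(a/A,b/B)\,e\bigl(M\sqrt{ab}+\vartheta_1a+\vartheta_2b\bigr).$$
Here $1\le A\le B$ and $\vartheta_1,\vartheta_2\in\{0,\pm\frac14\}$. The weight $w$ is supported in $[\frac12,2]^2$ and has bounded derivatives of each order. Throughout,
$$H=\sqrt{AB},\qquad F=MH=H^f .$$
The main new estimate is the following, in which $x_+=\max(x,0)$.

**Theorem 2.** *If $B\le H^{8/5}$ and $18/5\le f\le5$, then*
$$W\ll_\varepsilon H^{2-(5-f)/6+\ell(f)/4+\varepsilon},\qquad \ell(f)=\min\Bigl\{\frac{5f-4}{90},\ \frac{(44-10f)_+}{45}\Bigr\}.$$

For $f\ge22/5$ this saves $H^{(5-f)/6}$. The sixth-power analysis of [CGZZ] corresponds to a saving of $H^{2(5-f)/15}$.

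**Method and credits.** Wooley [Wo] treats the bivariate system $(\varphi_j(u),v\varphi_j'(u))$ as a univariate system in $u+vt$ modulo $t^2$. By nested localisation he reduces systems with non-vanishing Wronskian to Vinogradov's system, and so obtains the one-variable critical exponent $k(k+1)$.

This viewpoint suggests studying the first spacing problem, whose sums have a similar shape. A phase homogeneous of degree one has the form $vp(r)$, which is the coefficient of $t$ in $\mathcal P(r+vt)$ when $\mathcal P'=p$. On a thin sector, the phase of $W$ belongs to the family
$$p(r)=y_1+y_2r+\frac{\tau r^2}{1+xr}.$$
On each short interval this nonlinear family can be varied like the family of all cubic polynomials. Its critical exponent is therefore $12$, whereas fixing $x$ gives only $6$. Our $r$ are not integers, so we do not invoke Wooley's theorem. The input at each step is decoupling for the moment curve.

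The iteration in §3 also draws on Pramanik–Seeger [PS] and Beltran–Hickman–Sogge [BHS], and its weights are a form of refined decoupling [GIOW]. The counting by matrices in §4 comes from [BI, IM, Hu]. In §5 we use short Taylor expansions, as do [HB, CGZZ, Wa]. The gain over [Wa] comes from Theorem 2. No result of the preprints [CGZZ, LY, Wa] is used.

**Conventions.** We write $Y\lessapprox Z$ if $Y\ll_\varepsilon H^\varepsilon Z$ for all $\varepsilon>0$, and put $q_j=j(j+1)$. A function is *tame* if its derivatives of each order are uniformly bounded on the compact set in question.

Several definitions involve a constant $C$ that bounds supports and ranges. Every estimate is asserted for each fixed $C$, and a larger $C$ is allowed on the right-hand side.

## 2. Quoted results and the reduction

**(Q1)** [Iv, Chapters 3 and 13]. For $1\le N\le X$, with errors $O(X^{1/2+\varepsilon}N^{-1/2})$, the quantities $\Delta(X)$ and $E(X)$ equal respectively
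$$\frac{X^{1/4}}{\pi\sqrt2}\sum_{n\le N}\frac{d(n)}{n^{3/4}}\cos\Bigl(4\pi\sqrt{nX}-\frac\pi4\Bigr),\qquad -\frac{X^{1/4}}{\pi}\sum_{n\le N}\frac{r_2(n)}{n^{3/4}}\cos\Bigl(2\pi\sqrt{nX}+\frac\pi4\Bigr).$$
Here $r_2(n)=4\sum_{ab=n}\sin(\pi a/2)$.

**(Q2)** [GK, Theorem 2.9], [HB, Theorem 1]. Let $I\subset[B/C,CB]$ be an interval. Suppose that $|\varphi^{(j)}|\asymp F_0B^{-j}$ on $I$ for $1\le j\le6$, where $F_0\ge B$. Then $B^{-1}|\sum_{b\in I}e(\varphi(b))|$ is
$$\ll(F_0/B^4)^{1/14}\tag{2.1}$$
and also
$$\ll_\varepsilon B^\varepsilon\bigl((F_0/B^6)^{1/30}+B^{-1/30}+F_0^{-1/90}\bigr).\tag{2.2}$$

**(Q3)** [BDG], [GLYZ]. Let $J$ run over boundedly overlapping intervals of length $\asymp1/P$ in $[-2,2]$. Suppose that $\widehat{g_J}$ is supported within $O(P^{-j})$ of $\{(s,\dots,s^j):s\in J\}$. Then
$$\Bigl\|\sum_Jg_J\Bigr\|_{L^{q_j}(\mathbb R^j)}\ll_\varepsilon P^\varepsilon\Bigl(\sum_J\|g_J\|_{q_j}^2\Bigr)^{1/2}.$$

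**(Q4)** [BDG]. For $U\ge1$ and complex $c_u$,
$$\int_{[0,1]^k}\Bigl|\sum_{|u|\le U}c_ue(\alpha_1u+\dots+\alpha_ku^k)\Bigr|^{q_k}d\alpha\ll_\varepsilon U^\varepsilon\Bigl(\sum|c_u|^2\Bigr)^{q_k/2}.$$

**Reduction of Theorem 1.** Average (Q1) smoothly over $N\in[N_0,2N_0]$, where $N_0=X^{35/92}/8$. The error is $O(X^{57/184+\varepsilon})$. Write $n=ab$ and use smooth dyadic partitions in $a$ and $b$. This leaves $O(\log^2X)$ terms of size $\ll F^{1/2}H^{-2}|W|$, with $M\in\{\sqrt X,2\sqrt X\}$ and $H\le M^{35/92}$.

The trivial bound suffices when $F\le M^{57/46}$. It therefore remains to prove
$$W\lessapprox H^{2-s(f)},\qquad s(f)=\frac{57-11f}{92},\qquad\frac{127}{35}\le f\le\frac{57}{11}.\tag{2.3}$$

Suppose that $f\le59/13$. If $B\ge H^{8/5}$, then (2.1) gives (2.3), because $(32/5-f)/14\ge s(f)$ for $f\ge3.4$. Otherwise Theorem 2 gives (2.3), provided that
$$\ell(f)\le\frac{59-13f}{69}.$$
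For $f\le92/25$ the left side is at most $0.16$ and the right side exceeds $0.161$. On $[92/25,22/5]$ both sides are linear, and $\ell(f)=0$ for $f\ge22/5$. So the inequality holds throughout.

We prove Theorem 2 in §4, and (2.3) for $f\ge59/13$ in §5.

## 3. A large sieve

Let $\mathcal Z\subset(0,\infty)\times\mathbb R$ be a discrete set of points $(v,r)$. An *amplitude* is a smooth function $\psi$ supported in $[1/C,C]\times[-C,C]$ with $\|\psi\|_{C^{50}}\le1$. For a real function $p$ and $0<\delta\le1$, put
$$G(p;r_0,\delta)=\sup_\psi\Bigl|\sum_{(v,r)\in\mathcal Z}\psi\Bigl(v,\frac{r-r_0}\delta\Bigr)e(vp(r))\Bigr|,\qquad G(p)=G(p;0,1),$$
$$S(p;\delta)=1+\sum_{r_0\in\delta\mathbb Z,\ |r_0|\le C}G(p;r_0,\delta)^2 .$$
Adding a tame function to $p$ changes these quantities by bounded factors.

Consider a family $p=p_{y,\omega}$ with $\omega\in[-3,3]^m$. We assume that the numbers $e(vp(r))$, for $(v,r)\in\mathcal Z$, depend on $y$ only through its class in a torus $\mathbb T$ of measure $1$. We identify $p$ with its parameter and write $\Omega(\lambda)=\mathbb T\times[-\lambda,\lambda]^m$.

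Let $1\le k<d\le6$, let $H^{-10}\le\delta_k\le\dots\le\delta_{d-1}\le1$, and let $1\le Z\le H^{10}$. We make three hypotheses.

**(H1)** Each fixed compact subset of $(0,\infty)\times\mathbb R$ contains $O(Z)$ points of $\mathcal Z$. If $k\ge2$, then $O(Z\delta_k)$ of these have $r$ in any given interval of length $\delta_k$. For coefficients supported on these points, and each $\omega$,
$$\int_{\mathbb T}\Bigl|\sum c_{v,r}\,e(vp(r))\Bigr|^{q_k}dy\lessapprox\Bigl(\sum|c_{v,r}|^2\Bigr)^{q_k/2}.$$

**(H2)** Let $V$ be of the order of any fixed small power of $H$. Let $k<j\le d$, $|r_0|\le C$ and $V\delta_{j-1}\le\delta\le1/V$. Then there are smooth injections $\Psi_c:\Omega(2)\to\Omega(3)$, for $c\in[-1,1]^j$, with Jacobian $\asymp1$. They move $\omega$ by $O(1/V)$ and satisfy $\Psi_c\Psi_{-c}=\mathrm{id}$ where this is defined. Moreover
$$(\Psi_cp-p)(r_0+\delta s)=V(c_1s+\dots+c_js^j)+\mathcal E(c,s),$$
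where $\mathcal E$ is tame for $|s|\le2$, uniformly in $p$.

**(H3)** The set $\mathcal U\subset\Omega(1/2)$ has positive measure, and translating the parameter by an element of $\mathcal U$ changes $p$ by a tame function.

**Proposition 3.** *Assume (H1)–(H3). Let $p_i\in\Omega(1/2)$ be finitely many points. Let $\mathcal B$ be the number of ordered pairs $(i,i')$ for which $p_i+\mathcal U$ meets $p_{i'}+\mathcal U$. Put $N=2+(q_d-q_k)/2$. Then*
$$\Bigl(\sum_iG(p_i)^{q_d/N}\Bigr)^N\lessapprox\frac{\mathcal B\,Z^{q_k/2}}{|\mathcal U|}\prod_{j=k}^{d-1}\Bigl(\sum_iS(p_i;\delta_j)\Bigr)^{j+1}.$$

*Proof.* Put $\Pi(p)=\prod_{j=k}^{d-1}S(p;\delta_j)^{j+1}$. Let $\psi$ be a smooth function supported in a fixed compact set, with $|\psi|\le1$, and put $\|\psi\|=1+\|\psi\|_{C^{50}}$. In Steps 1–4 we show that
$$\int_{\Omega(1)}\Bigl|\sum_{\mathcal Z}\psi(v,r)e(vp(r))\Bigr|^{q_d}\frac{dp}{\Pi(p)}\lessapprox\|\psi\|^{q_d-q_k}Z^{q_k/2}.\tag{3.1}$$
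Fix a small $\varepsilon_0>0$. Let $P\asymp H^{\varepsilon_0}$ be a power of $2$, and put $V=P^7$. We may lose a factor $V^{O(1)}$ with an absolute exponent, and constants depending on $\varepsilon_0$.

*Step 1: a tree of sums.* Fix a smooth $\chi\ge0$, supported in $(-1,1)$, with $\sum_n\chi(s-n)=1$. Split $\psi$ into the $O(V^2)$ pieces
$$\psi(v,r)\,\chi(V(v-v_0))\,\chi(V(r-r_0)),\qquad v_0,r_0\in V^{-1}\mathbb Z .$$
It suffices to treat one piece. This is the root of the tree, and it has centre $r_0$ and scale $1/V$.

A node $I$ has a centre $r_I$, a scale $\delta$ and a weight $\psi_I$. Its children $J$ have scale $\delta/P$ and centres $r_J\in(\delta/P)\mathbb Z$. Their weights are the non-zero functions $\psi_J=\psi_I\,\chi(P(r-r_J)/\delta)$. Put
$$G_I(p)=\sum_{\mathcal Z}\psi_I(v,r)e(vp(r)),$$
so that $G_I=\sum_JG_J$.

Let $\delta_d^*=1/V$. For $k\le j<d$, let $\delta_j^*$ be the largest scale that is less than $V\delta_j$. Then $V^{-1}\le\delta_j^*/\delta_j\le V$. We stop the tree at scale $\delta_k^*$. Its depth is bounded in terms of $\varepsilon_0$, so $O(1)$ nodes of a given scale share any one centre.

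*Step 2: weights.* For a node $K$ of scale $\delta'$, define $G_K^\sharp(p)$ in the same way as $G(p;r_K,\delta')$, but with a different class of test functions. These are supported in $[1/C,C]\times[-1,1]$, and their derivatives of order $i\le50$ are bounded by $V^i$. Then
$$|G_K|\ll\|\psi\|\,G_K^\sharp.\tag{3.2}$$

Count each node among its own descendants. Let $n(I)$ be the number of leaves descending from $I$. Let $\sigma_i(I)$ be the sum of $\delta_k+(G_K^\sharp)^2$ over the descendants $K$ of $I$ that have scale $\delta_i^*$. Put
$$\Pi_j(I)=n(I)^{q_k/2-1}\prod_{i=k}^{j-1}\sigma_i(I)^{i+1}.$$
The exponents here add up to $q_j/2-1$.

Let $k<j\le d$, let $I$ have scale $\delta\in(\delta_{j-1}^*,\delta_j^*]$, and put $w_I=\Pi_j(I)^{1/(q_j/2-1)}$. This is a geometric mean of quantities that are additive over children. Hölder's inequality therefore gives $w_I\ge\sum_Jw_J$.

Since $\delta\ge V\delta_{j-1}$, hypothesis (H2) supplies maps $\Psi_c$ at $(r_I,\delta)$. The derivatives of order $i$ of $e(\pm v(\Psi_cp-p))$ with respect to $(v,s)$ are $O(V^i)$. Hence $G_K^\sharp(\Psi_cp)\asymp G_K^\sharp(p)$ for every descendant $K$ of $I$. The same then holds for $w_I$ and each $w_J$.

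*Step 3: one generation.* Let $I$ be as above and write $q=q_j$. We claim that, for $1\le\lambda\le3/2$ and some $\lambda'=\lambda+O(1/V)$,
$$\int_{\Omega(\lambda)}\frac{|G_I|^q}{\Pi_j(I)}\ll_\varepsilon P^\varepsilon\sum_J\int_{\Omega(\lambda')}\frac{|G_J|^q}{\Pi_j(J)},\tag{3.3}$$
up to an error smaller than any fixed power of $1/H$.

Fix $p$. Let $\chi_0(c)$ be a smooth cutoff to $[-1,1]^j$ that equals $1$ on $[-\frac12,\frac12]^j$, and put $g_J(c)=\chi_0(c)G_J(\Psi_cp)$. On the root we have $v=v_0+O(1/V)$. By (H2), each term of $g_J$ is therefore a compactly supported tame function of $c$ multiplied by
$$e\bigl(v_0V(c_1s+\dots+c_js^j)\bigr),\qquad s=(r-r_I)/\delta .$$

Truncate the Fourier transform of each tame factor smoothly at radius $P$. The error in $L^q$ is smaller than any fixed power of $1/P$. It is negligible, since there are $H^{O(1)}$ terms and all weights are at least $H^{-O(1)}$. After rescaling by $v_0V$ we may apply (Q3), because $P/V\le P^{-j}$. Together with Hölder's inequality this gives
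$$\Bigl\|\sum_Jg_J\Bigr\|_q^q\ll P^\varepsilon\Bigl(\sum_J\|g_J\|_q^2\Bigr)^{q/2}\le P^\varepsilon\,w_I(p)^{q/2-1}\sum_J\frac{\|g_J\|_q^q}{w_J(p)^{q/2-1}} .$$

Divide by $w_I(p)^{q/2-1}$ and integrate over a set $\Omega(\lambda+O(1/V))$ that contains every $\Psi_{-c}\Omega(\lambda)$. By Step 2 the weights may be evaluated at $\Psi_cp$ instead of $p$. For each fixed $c$, the change of variable $p\mapsto\Psi_cp$ now gives (3.3).

*Step 4: iteration.* Start at the root with $j=d$, and apply (3.3) until the scale $\delta_{j-1}^*$ is reached. For a node $K$ of that scale, (3.2) and $q_j-q_{j-1}=2j$ give
$$\frac{|G_K|^{q_j}}{\Pi_j(K)}\ll\|\psi\|^{2j}\,\frac{|G_K|^{q_{j-1}}}{\Pi_{j-1}(K)} .$$
Continue with $j-1$ in place of $j$. The factors $P^\varepsilon$ multiply to $H^{O(\varepsilon)}$, and the domains stay inside $\Omega(3/2)$.

At a leaf we have $\Pi_k(K)=1$. At the root $I_0$ we have
$$\Pi_d(I_0)\ll V^{O(1)}\delta_k^{1-q_k/2}\,\Pi .$$
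Indeed $G_K^\sharp\le V^{50}G(p;r_K,\delta_i^*)$, and passing from scale $\delta_i^*$ to scale $\delta_i$ by a partition of unity costs $V^{O(1)}$. So the contribution of this root to (3.1) is
$$\lessapprox V^{O(1)}\|\psi\|^{q_d-q_k}\,\delta_k^{1-q_k/2}\sum_{K\text{ leaf}}\int_{\Omega(2)}|G_K|^{q_k}\lessapprox V^{O(1)}\|\psi\|^{q_d-q_k}Z^{q_k/2},$$
by (H1). Since $\varepsilon_0$ is arbitrary, (3.1) follows.

*Step 5: sampling.* Every amplitude is a fixed cutoff multiplied by a Fourier series over $n\in\mathbb Z^2$ with coefficients $O((1+|n|)^{-50})$. Apply (3.1) to each term and use Minkowski's inequality. The resulting series converges because $50q_k/q_d>2$. Thus $\Phi=G^{q_d}/\Pi$ satisfies
$$\int_{\Omega(1)}\Phi\lessapprox Z^{q_k/2}.$$
By (H3), $\Phi\asymp\Phi(p_i)$ on $p_i+\mathcal U$. The Cauchy–Schwarz inequality gives
$$\sum_i\Phi(p_i)^{1/2}\ll\frac1{|\mathcal U|}\int\Phi^{1/2}\sum_i1_{p_i+\mathcal U}\lessapprox\Bigl(\frac{\mathcal BZ^{q_k/2}}{|\mathcal U|}\Bigr)^{1/2}.$$
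Finally,
$$G^{q_d/N}=(\Phi^{1/2})^{2/N}\prod_{j=k}^{d-1}S(\cdot\,;\delta_j)^{(j+1)/N},$$
and these exponents add up to $1$. Hölder's inequality completes the proof. ∎

## 4. Proof of Theorem 2

Put $\kappa=B/H$, so that $1\le\kappa\le H^{3/5}$. The points $n=(\kappa a,b/\kappa)$ with $a,b\in\mathbb Z$ form a unimodular lattice $\Lambda_0$. The phase of $W$ is $\phi(n)=M\sqrt{n_1n_2}$ plus a linear form. Define
$$W^*(\rho,\delta)=\sup_\psi\Bigl|\sum_{n\in\Lambda_0}\psi\Bigl(\frac{n_1}H,\frac{n_2/n_1-\rho}\delta\Bigr)e(\phi(n))\Bigr|,$$
$$\mathcal A(\delta)=1+H^{-2}\sum_{\rho\in\delta\mathbb Z\cap[1/C,C]}W^*(\rho,\delta)^2,$$
where $\psi$ runs over amplitudes.

For $H^{2/3}\le R\le H^2$ we write
$$L=H/R,\qquad T=F/R^4,\qquad W_\rho=W^*(\rho,R^{-2}),$$
with $\rho$ running over $R^{-2}\mathbb Z\cap[1/C,C]$. Put
$$\zeta=g_\rho n=\bigl(n_1/R,\ R(n_2-\rho n_1)\bigr),\qquad\Lambda_\rho=g_\rho\Lambda_0 .$$
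The sector defining $W_\rho$ lies in the region $\zeta_1\asymp L$, $\zeta_2\ll L$. If $T\le R^2$, Taylor's theorem shows that in this region
$$\phi(n)=\nabla\phi(1,\rho)\cdot n-\frac{T}{8\rho^{3/2}}\,\frac{\zeta_2^2}{L\zeta_1}+(\text{a tame function of }\zeta/L).\tag{4.1}$$

### 4.1. Degenerate sectors and the finest scale

Let $\lambda_\rho$ be the length of a shortest non-zero vector of $\Lambda_\rho$. A disc of radius $Y$ contains $O(1+Y/\lambda_\rho+Y^2)$ points of $\Lambda_\rho$. The same holds for the dual lattice, which is a rotation of $\Lambda_\rho$.

Call $\rho$ *degenerate* if $L<1$ or $\lambda_\rho<1/L$. Counting non-zero lattice points gives $W_\rho\ll L/\lambda_\rho$ if $\rho$ is degenerate, and $W_\rho\ll L^2$ otherwise.

**Lemma 4.** *We have $\lambda_\rho\ge1/R$ and $\sum_\rho\lambda_\rho^{-2}\lessapprox R^2$. Consequently*
$$\sum_{\rho\ \mathrm{degenerate}}W_\rho^2\lessapprox H^2 .$$

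*Proof.* Suppose that $0<|g_\rho n|\le\lambda<1$. Since $R\ge\kappa$, we have $n_1\ne0$. Hence $\kappa\le|n_1|\le\lambda R$ and $n_2\ll|n_1|$.

For dyadic $Y\le\lambda R$ there are $O(Y^2)$ such vectors $n$ with $|n_1|\asymp Y$. Each of them occurs for $O(\lambda R/Y)$ values of $\rho$. So $\lambda_\rho\le\lambda$ for only $O(\lambda^2R^2)$ values of $\rho$. Now sum over dyadic $\lambda$. ∎

**Lemma 5.** $\mathcal A(F^{-1/2})\lessapprox1$.

*Proof.* Take $R=F^{1/4}$, so that $T=1$ and $R^2/L^2=M/H$. If $L<1$, Lemma 4 applies. Suppose that $L\ge1$. By (4.1) and Poisson summation,
$$W_\rho\ll L^2\sum_{Y=1,2,4,\dots}Y^{-50}N_Y(\rho).$$
Here $N_Y(\rho)$ counts the points of the dual of $\Lambda_\rho$ in a disc of radius $Y/L$. Each point counted gives a pair $(i,j)\in\mathbb Z^2$ with
$$\frac{i-\vartheta_1}\kappa=\frac M2\rho^{1/2}+e_1,\qquad\kappa(j-\vartheta_2)=\frac M2\rho^{-1/2}+e_2,$$
where $|e_1+\rho e_2|\le Y/H$ and $|e_2|\le YR^2/H$. Multiplying the two equations, we get
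$$(i-\vartheta_1)(j-\vartheta_2)=M^2/4+O(Y^2M/H).$$

If $Y\le H^{1/2}$, the divisor bound leaves $\lessapprox Y^2M/H$ pairs $(i,j)$. By the equation for $j$, each pair occurs for $O(Y)$ values of $\rho$. If $Y>H^{1/2}$, then trivially $\sum_\rho N_Y(\rho)\ll Y^2R^3\le Y^8$. In both cases
$$\sum_\rho N_Y(\rho)\lessapprox Y^8R^2/L^2 .$$

The bound for lattice points in a disc gives $N_Y^2\ll Y^2N_Y+Y^4(L\lambda_\rho)^{-2}$. By Lemma 4, $\sum_\rho N_Y^2\lessapprox Y^{10}R^2/L^2$. Hence $\sum_\rho W_\rho^2\lessapprox L^2R^2=H^2$. ∎

### 4.2. The large sieve for sectors

Let $\mathbb E$ denote $R^{-2}$ times the sum over the non-degenerate $\rho$.

**Lemma 6.** *Suppose that $H^{2/3}\le R\le H$ and $1\le T\le R^2$. Put*
$$\mathcal L=L^2\Bigl(1+\frac{T^2}{R^2}+\frac{\kappa T}H\Bigr).$$
*Then*
$$\bigl(\mathbb E\,(W_\rho/L)^{3/2}\bigr)^4\lessapprox\mathcal L,\tag{4.2}$$
$$\bigl(\mathbb E\,(W_\rho/L)^{12/7}\bigr)^7\lessapprox\mathcal L\,\mathcal A(R^{-2}T^{-1/3})^3.\tag{4.3}$$

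*Proof. A common lattice.* Using a reduced basis, write $\Lambda_\rho=h(\lambda\mathbb Z\times\lambda^{-1}\mathbb Z)$. Here $\lambda\asymp\lambda_\rho$ is dyadic and $h$ lies in a fixed compact subset of $SL_2(\mathbb R)$.

We can therefore divide the non-degenerate $\rho$ into $O(\log H)$ classes with the following properties. Within a class, $\rho$ lies in an interval of small constant length, and $\Lambda_\rho=h_\rho\Lambda$. The lattice $\Lambda$ is fixed and unimodular, its shortest vector has length $\gg1/L$, and $h_\rho$ is within a small constant of the identity. It suffices to treat one class.

Write
$$h_\rho=\begin{pmatrix}1&0\\ \beta&1\end{pmatrix}\begin{pmatrix}\gamma&\gamma x\\0&1/\gamma\end{pmatrix},\qquad\zeta=h_\rho\xi,\qquad v=\xi_1/L,\qquad r=\xi_2/\xi_1 .$$
Let $\mathcal Z$ consist of the points $(v,r)$ with $\xi\in\Lambda$ and $\xi_1>0$. By (4.1), $\phi(n)$ differs by a tame function from $vp_\rho(r)$, where $p_\rho$ has the form
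$$p(r)=L(y_1+y_2r)+\frac{\tau r^2}{1+xr},\tag{4.4}$$
with $\tau=-\frac18T(\gamma\sqrt\rho)^{-3}$.

We parametrise the functions (4.4) by
$$y\in\mathbb R^2/\Lambda^*,\qquad \tau=\tau_0(1+c_0\omega_1),\qquad x=c_0\omega_2 .$$
Here $|\tau_0|\asymp T$ and $c_0$ is a small constant. If the classes are fine enough, then every $p_\rho$ lies in $\Omega(1/2)$.

The change of variable from $r$ to $R^2(n_2/n_1-\rho)$ is a Möbius map close to the identity. Hence
$$W_\rho\ll G(p_\rho),\qquad\sum_\rho S(p_\rho;\delta)\ll H^2\mathcal A(\delta R^{-2}).\tag{4.5}$$

*The hypotheses of Proposition 3.* Take $k=1$, $d\in\{2,3\}$, $\delta_1=T^{-1/2}$, $\delta_2=T^{-1/3}$ and $Z=L^2$. Then (H1) follows from Parseval's identity. For (H3), let $\mathcal U$ be given by $|y|\ll1/L$ and $|\omega|\ll1/T$, with small constants. Then $|\mathcal U|\asymp L^{-2}T^{-2}$.

To check (H2), put $u=r-r_0$. The function (4.4) is exactly
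$$a_0+a_1u+a_2u^2+a_3u^3+\frac{a_3^2u^4}{a_2-a_3u},\qquad a_2=\frac\tau{(1+xr_0)^3},\quad a_3=\frac{-\tau x}{(1+xr_0)^4}.$$
The map $\omega\mapsto(a_2,a_3)/T$ is a diffeomorphism onto its image, and both it and its inverse are tame.

For $j\in\{2,3\}$, let $\Psi_c$ add $Vc_i\delta^{-i}$ to $a_i$ for $1\le i\le j$. Since $\delta\ge VT^{-1/j}$, the coefficients $a_2$ and $a_3$ move by at most $T/V$. So $\omega$ moves by $O(1/V)$, with Jacobian $\asymp1$, and $y$ is translated by an amount independent of $y$.

The expression $a_3^2/(a_2-a_3u)$ is smooth and homogeneous of degree one in $(a_2,a_3)$. Thus $\mathcal E$ and all its derivatives are $O(\delta^4\cdot V\delta^{-3})=O(1)$. This proves (H2).

*The pair count.* We claim that
$$\mathcal B\lessapprox R^2+\frac{R^4}{T^2}+\frac{\kappa R^4}{HT}.\tag{4.6}$$
Suppose that $(\rho,\rho')$ is counted by $\mathcal B$, and put $\mu=\sqrt{\rho/\rho'}$. Then $x'-x\ll1/T$ and $\gamma'/\gamma=\mu+O(1/T)$. The matrix $Q=g_{\rho'}^{-1}h_{\rho'}h_\rho^{-1}g_\rho$ preserves $\Lambda_0$. Multiplying out gives
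$$Q=\begin{pmatrix}1&0\\ \rho'&1\end{pmatrix}\begin{pmatrix}\mu+O(1/T)&c\\O(R^{-2})&\mu^{-1}+O(1/T)\end{pmatrix}\begin{pmatrix}1&0\\-\rho&1\end{pmatrix}=\begin{pmatrix}m_1&\kappa^2m_2\\ \kappa^{-2}m_3&m_4\end{pmatrix}.$$
Here the $m_i$ are integers with $m_1m_4-m_2m_3=1$. Also $c=\kappa^2m_2\ll R^2/T$ and $m_1,m_4\ll1+|c|$.

The vector $Q(1,\rho)^{\mathsf T}$ has first coordinate $\mu+O(1/T)$, which is $\asymp1$, and slope $\rho'+O(R^{-2})$. Thus $Q$ and $\rho$ leave $O(1)$ choices for $\rho'$. Multiplying the two coordinates of this vector, we find that
$$\Theta(\rho):=(m_1+c\rho)(\kappa^{-2}m_3+m_4\rho)-\rho\ll1/T.\tag{4.7}$$

Suppose first that $c\ne0$. Since $\det Q=1$, we have $\Theta'(\rho)=2c(\kappa^{-2}m_3+m_4\rho)$. This has size $\asymp|c|$ on an interval containing all the relevant $\rho$. By (4.7), each $Q$ therefore accounts for $O(R^2/(T|c|))$ pairs. By the divisor bound there are $\lessapprox Y^2$ matrices with $|c|\asymp Y$. Summing over dyadic $Y\ll R^2/T$ gives $\lessapprox R^4/T^2$ pairs.

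Suppose next that $c=0$. Then $m_1=m_4=1$, and (4.7) gives $m_3\ll\kappa^2/T$. The case $m_3=0$ contributes $O(R^2)$ pairs.

For $m_3\ne0$ we also use the closeness of the parameters $y$. As a function of $\xi$, the difference $\phi(Qn)-\phi(n)$ is a linear form from $\Lambda^*$ plus a tame function of $\xi/L$. Differentiate it at $n=(H,\rho H)$ along the lattice vector $(0,1/\kappa)$. In the coordinates $\xi$ this vector has length $O(R/\kappa)$. It follows that
$$\frac M{2\kappa}\Bigl((\rho+m_3\kappa^{-2})^{-1/2}-\rho^{-1/2}\Bigr)$$
lies within $O(R^2/B)$ of an integer.

The derivative of this expression in $\rho$ has size $D\asymp M|m_3|/\kappa^3$, and $1\ll D\ll R^4/B$. So the number of possible $\rho$ is $O(R^4/B+D)=O(R^4/B)$. There are $O(\kappa^2/T)$ non-zero values of $m_3$, and (4.6) follows.

Thus $\mathcal B/(R^4|\mathcal U|)\lessapprox\mathcal L$. Note that $\delta_1R^{-2}=F^{-1/2}$. Proposition 3, together with (4.5) and Lemma 5, now gives (4.2) when $d=2$ and (4.3) when $d=3$. ∎

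### 4.3. Choice of parameters

Choose $R$ so that $T=H^{(5f-4)/15}$. Then $R^2=TH^{2/5}$. The hypotheses of Lemma 6 hold. Moreover $T\ge R$ and $\kappa T/H\le T^2/R^2$, so $\mathcal L\asymp L^2T^2/R^2$.

Put $R_1=RT^{1/6}$. A partition of unity gives $W\ll\sum_\rho W_\rho$. By Lemma 4 and the Cauchy–Schwarz inequality, the degenerate $\rho$ contribute $\lessapprox RH=H^2/L$. Hence (4.3) yields
$$W\lessapprox\frac{H^2}L\,\mathcal L^{1/12}\mathcal A(R_1^{-2})^{1/4}\asymp H^2\,(F/H^5)^{1/6}\,\mathcal A(R_1^{-2})^{1/4}.$$
It remains to show that $\mathcal A(R_1^{-2})\lessapprox H^{\ell(f)}$.

First, a sector of width $R_1^{-2}$ splits into $O(T^{1/6})$ sectors of width $F^{-1/2}$. By the Cauchy–Schwarz inequality and Lemma 5,
$$\mathcal A(R_1^{-2})\lessapprox T^{1/6}=H^{(5f-4)/90}.$$

Second, the parameters attached to $R_1$ are $L_1=H^{(44-10f)/45}$ and $T_1=T^{1/3}$. If $L_1<1$, then Lemma 4 gives $\mathcal A(R_1^{-2})\lessapprox1$. Otherwise $f\le22/5$ and $T_1\le H^{2/5}$, so Lemma 6 applies at $R_1$ with $\mathcal L\ll L_1^2$. By (4.2) and the bound $W_\rho\ll L_1^2$,
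$$\mathbb E\,(W_\rho/L_1)^2\ll L_1^{1/2}\,\mathbb E\,(W_\rho/L_1)^{3/2}\lessapprox L_1 .$$
With Lemma 4 this gives $\mathcal A(R_1^{-2})\lessapprox L_1$. Theorem 2 is proved. ∎

## 5. The range $f\ge59/13$

If $f\ge99/20$, then (2.3) follows from (2.2) and partial summation. If $B\ge H^{3/2}$, it follows from (2.1), because $(6-f)/14\ge s(f)$ for $f\ge4$. So we assume that
$$59/13\le f\le99/20,\qquad B\le H^{3/2}.$$

### 5.1. Short sums

Write $D_h\varphi(a,b)=\varphi(a,b+h)-\varphi(a,b)$. Call $\varphi$ *admissible* if it is obtained from the phase of $W$ by at most two operations $D_{h_i}$, with integers $1\le h_i\le BH^{-1/2}$. Its *size* is $H^g=F\prod_i(h_i/B)$.

Up to linear terms, $\varphi=M\sqrt a\,\Gamma(b)$, where the derivatives of $\Gamma$ are asymptotic to those of a monomial with half-integral exponent. Hence, for $a\asymp A$, $b\asymp B$ and each fixed $j\ge1$,
$$|\partial_b^j\varphi|\asymp H^gB^{-j},\qquad\bigl|(\Gamma^{(j)}/\Gamma^{(j+1)})'\bigr|\asymp1.\tag{5.1}$$

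Below, $a\in[A/C,CA]$ and $b\in[B/C,CB]$, and $I$ runs over subintervals of $[B/C,CB]$. Put $z=\lceil B/H\rceil$ and, for $1\le U\le H^{1/2}$,
$$\Sigma(\varphi)=H^{-2}\sum_a\max_I\Bigl|\sum_{b\in I}e(\varphi(a,b))\Bigr|,$$
$$m(U)=\frac1U+\frac1{H^2U^2}\sum_{a,b}\sup_\psi\Bigl|\sum_u\psi(1,u/U)\,e(\varphi(a,b+zu))\Bigr|^2 .$$
Averaging over the shifts $b\mapsto b+zu$ gives
$$\Sigma(\varphi)\ll m(U)^{1/2}+U/H.\tag{5.2}$$
Removing the supremum by Fourier series and expanding the square gives
$$m(U)\ll U^{-1}+\max_{1\le u\le CU}\Sigma(D_{zu}\varphi).\tag{5.3}$$
The phase $D_{zu}\varphi$ has size $\asymp uH^{g-1}$. Finally, put
$$\lambda_j=H^{g-j},\qquad U_j=\lambda_{j+1}^{-1/(j+1)}=H^{1-g/(j+1)}.$$

**Proposition 7.** *Let $k\in\{3,4\}$ and $B\le H^{(2k+1)/(k+2)}$. Let $\varphi$ be admissible of size $H^g$, with $k+\frac12\le g\le k+1$. Suppose that $m(U_k)\lessapprox H^{-\nu}$, where $0\le\nu\le1-g/(k+1)$. Then $\Sigma(\varphi)\lessapprox H^{-\sigma}$, where*
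$$q_{k+2}\,\sigma=2-\Bigl(\frac{k+2}{k+3}\,g-k\Bigr)_++\frac{2(k+2-g)}{k+1}+(k+3)\nu .$$

*Proof. The large sieve.* Let $d\in\{k+1,k+2\}$ and $U=U_d$. Put
$$\alpha_j(a,b)=z^j\,\partial_b^j\varphi(a,b)/j!,$$
so that $|\alpha_j|\asymp\lambda_j$. Since $\lambda_{d+1}U^{d+1}=1$, the phase $\varphi(a,b+zu)$ differs from $\sum_{j=0}^d\alpha_ju^j$ by a tame function of $u/U$.

We apply Proposition 3 with $\mathcal Z=\{(1,u/U):u\in\mathbb Z\}$, $Z=U$ and $\delta_j=U_j/U$. The family is
$$p(r)=\sum_{j=1}^d\alpha_j(Ur)^j,\qquad(\alpha_1,\dots,\alpha_k)\in(\mathbb R/\mathbb Z)^k,\qquad\alpha_j=C\lambda_j\omega_j\quad(k<j\le d).$$
Then (H1) follows from (Q4).

For (H2), let $\Psi_c$ add the polynomial $V\sum_{i\le j}c_i((r-r_0)/\delta)^i$ to $p$. For $k<l\le j$, the coefficient $\alpha_l$ changes by
$$\ll V\sum_{i=l}^j(\delta U)^{-i}U^{i-l}\ll\sum_{i=l}^jV^{1-i}\lambda_iU^{i-l}\ll\lambda_l/V,$$
because $\delta U\ge VU_{j-1}\ge VU_{i-1}$. So (H2) holds with $\mathcal E=0$.

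For (H3), take the box $|\alpha_j|\le\frac12U^{-j}$. Its measure is
$$|\mathcal U|\asymp U^{-q_d/2}\prod_{j=k}^{d-1}U_j^{j+1}.$$

The sample points $p_{a,b}$ have coefficients $\alpha_j(a,b)$, and
$$H^{-2}\sum_{a,b}S(p_{a,b};\delta_j)\ll UU_j\,m(U_j).$$
Since $q_d/N\ge2$, Proposition 3 gives
$$m(U_d)\lessapprox U_d^{-1}+\Bigl(\frac{\mathcal B_d}{H^4}\prod_{j=k}^{d-1}m(U_j)^{j+1}\Bigr)^{2/q_d},\tag{5.4}$$
where $\mathcal B_d$ is the number of close pairs.

*The pair count.* Put $\eta=U/H=H^{-g/(d+1)}$. Let $\mathcal B^0$ count the pairs $(a,b),(a',b')$ with $|\alpha_j-\alpha_j'|\le U^{-j}$ in $\mathbb R$ for all $k\le j\le d$. The $j$th condition implies
$$\alpha_j'/\alpha_j=1+O(\eta^{d+1-j}).$$
If two consecutive ratios are $1+O(\eta')$, then (5.1) gives $b'-b\ll\eta'B$, and hence also $a'-a\ll\eta'A$.

In $\mathcal B_d$ the condition on $\alpha_k$ holds only modulo $1$. Each possible nearest integer to $\alpha_k-\alpha_k'$ accounts for $O(\mathcal B^0)$ pairs. To see this, divide $\mathbb R^{d-k+1}$ into boxes with sides $U^{-j}$ and apply the Cauchy–Schwarz inequality to the numbers of points in the boxes.

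Let $d=k+1$. There are $O(\lambda_k)$ possible integers. The hypotheses give $\eta^2B\le1$ and $\eta^3H^2\le1$. So the pairs in $\mathcal B^0$ with $a'=a$ number $O(H^2)$.

For the other pairs put $h=a'-a$, so that $1\le|h|\ll\eta A$. There are $O(\eta B^2)$ choices for $(b,b')$. Given $b$, $b'$ and $h$, the condition on $\alpha_k$ determines $h/a$ to within $O(\eta^2)$. This leaves $O(\eta^2A^2/|h|)$ values of $a$. Therefore $\mathcal B^0\lessapprox H^2+\eta^3H^4\ll H^2$, and
$$\mathcal B_{k+1}H^{-4}\lessapprox H^{-(k+2-g)}.$$

Let $d=k+2$. The conditions on $\alpha_{k+1}$ and $\alpha_{k+2}$ force $a'/a$ and $b'/b$ to be $1+O(\eta)$. So there are $O(1+\eta\lambda_k)$ possible integers. Here $\eta\le H^{-1/2}$. In $\mathcal B^0$ we therefore have $a'-a\ll\eta^2A\le1$. Given $a$, $b$ and $a'$, the condition on $\alpha_k$ determines $b'$ to within $O(\eta^3B)=O(1)$. Therefore $\mathcal B^0\ll H^2$, and
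$$\mathcal B_{k+2}H^{-4}\ll H^{-2}\bigl(1+H^{(k+2)g/(k+3)-k}\bigr).$$

*Conclusion.* By (5.4) with $d=k+1$,
$$m(U_{k+1})^{k+2}\lessapprox H^{-2(k+2-g)/(k+1)-2\nu}.$$
The term $U_{k+1}^{-1}$ is absorbed because $k\ge3$ and $\nu\le1-g/(k+1)$. Now (5.4) with $d=k+2$ gives $m(U_{k+2})\lessapprox H^{-2\sigma}$. Here the term $U_{k+2}^{-1}\le H^{-2/7}$ is absorbed because $\sigma<1/8$. Finally, apply (5.2) with $U=U_{k+2}$. ∎

### 5.2. Completion of the proof

Let $\varphi_0$ be the phase of $W$, so that $g=f$ and $U_4=H^{1-f/5}$. We first show that
$$\Sigma(D_{zu}\varphi_0)\lessapprox H^{-(1-f/5)}\qquad(1\le u\le CU_4).\tag{5.5}$$

The phase $\varphi=D_{zu}\varphi_0$ has size $H^g$, where $f-1\le g\le4f/5+O(1/\log H)$. In particular $7/2<g<4$. Since $1-f/5\le6/65$, it suffices to prove $\Sigma(\varphi)\lessapprox H^{-\sigma}$ for some
$$\sigma\ge\min\{6/65,\ 1-g/4\}.$$

If $B\ge H^{7/5}$, then (2.1) gives $\sigma=4/35$, which is enough.

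Suppose that $B\le H^{7/5}$. The phases that occur in (5.3) for $\varphi$, with $U=H^{1-g/4}$, have size between $H^{5/2}$ and $O(H^3)$. By (2.1), we may apply Proposition 7 with $k=3$ and $\nu=\min\{1/14,\,1-g/4\}$. This gives
$$30\sigma=2-(5g/6-3)_++(5-g)/2+6\nu .$$
For $g\le26/7$ the right side is at least $125/42$, which exceeds $30\cdot6/65$. For $g\ge26/7$ it equals $27/2-17g/6$, which exceeds $30(1-g/4)$. This proves (5.5).

By (5.3) and (5.5), Proposition 7 applies to $\varphi_0$ with $k=4$ and $\nu=1-f/5$. By partial summation, $W\ll H^2\,\Sigma(\varphi_0)\lessapprox H^{2-\sigma}$, where
$$42\sigma=\frac{57-9f}5-\Bigl(\frac{6f}7-4\Bigr)_+ .$$
At $f=59/13$ we have $\sigma=1/13=s(f)$. The slope of $\sigma$ as a function of $f$ is at least $-31/490$, while $s(f)$ has slope $-11/92<-31/490$. Hence $\sigma\ge s(f)$ throughout the range.

This completes the proof of (2.3), and so of Theorem 1. ∎
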